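\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[mathscr]{eucal}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\A}{\mathscr A}
\newcommand{\En}{\mathscr E}
\newcommand{\K}{\mathscr K}
\newcommand{\G}{\mathscr G}
\newcommand{\1}{\mathbf 1}
\newcommand{\dd}{\mathrm d}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Cov}{Cov}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\step}[1]{\par\medskip\noindent{\scshape #1.}\hskip0.4cm}

\begin{document}

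\title[The mass of weakly pinned Laplacian models]{Exact mass asymptotics and oscillating Ornstein--Zernike decay for weakly pinned Laplacian models in dimensions $d\ge4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the long-distance behaviour of the covariance of the Gaussian Laplacian (membrane) model on $\Z^d$, $d\ge4$, under $\delta$-pinning of small strength $\eps$. The covariance obeys an Ornstein--Zernike law with a complex decay rate and changes sign infinitely often along every ray. The mass is asymptotic to an explicit constant times $\eps^{1/4}$ for $d\ge5$, and to $2^{5/4}\pi^{5/8}\eps^{1/4}|\log\eps|^{-3/8}$ for $d=4$. This proves Schweiger's conjecture that his lower bounds on the mass have the optimal order. The proof also covers the free field in $d\ge2$, where it gives the exact asymptotics of the mass left open by Bolthausen and Velenik.
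\end{abstract}
\maketitle

\section{Introduction and main results}

\subsection{The models}
Fix $s\in\{1,2\}$ and $d\ge2s$. Let $\Delta u(x)=\sum_{|y-x|=1}(u(y)-u(x))$, and let $L=(-\Delta)^s$, with symbol $\omega(k)=(\sum_i(2-2\cos k_i))^s$. For a finite set $\Lambda\subset\Z^d$ and $\eps>0$ the pinning model is
\begin{equation}\label{model}
\gamma_\Lambda(\dd\phi)=\frac1{Z_{\Lambda,\eps}}\,e^{-\frac12\langle\phi,L\phi\rangle}\prod_{x\in\Lambda}\big(\dd\phi_x+\eps\delta_0(\dd\phi_x)\big)\prod_{x\notin\Lambda}\delta_0(\dd\phi_x).
\end{equation}
Our main interest is the Laplacian, or membrane, model $s=2$. The case $s=1$ is the free field. The covariance $C_\eps(x)=\lim_{\Lambda\uparrow\Z^d}\gamma_\Lambda(\phi_0\phi_x)$ exists, and the \emph{mass} in the direction $\theta\in\mathbb S^{d-1}$ is
\begin{equation}\label{mass}
m_\eps(\theta)=-\limsup_{k\to\infty}\frac1k\log|C_\eps(\lfloor k\theta\rfloor)|.
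\end{equation}

Arbitrarily weak pinning localises the free field and makes it massive \cite{DV,IV}. Bolthausen and Velenik \cite{BV} found the order of $m_\eps$ as $\eps\to0$. In the remark after their Theorem~2.3 they formulate exact asymptotics in $d=2$ as the result one would expect, and note that their techniques do not reach it. Sharp small-potential estimates are known for the related Lyapunov exponents of random walks in i.i.d.\ potentials \cite{KMZ,MM}.

For the Laplacian model, Bolthausen, Cipriani and Kurt proved stretched exponential decay for $d\ge4$ \cite{BCK16} and exponential decay for $d\ge5$ \cite{BCK17}. The closest earlier work is that of Schweiger \cite{Sch}, who proved the lower bounds on $m_\eps$ recalled in Proposition~\ref{known}. He conjectured that they have the optimal order, and predicted from a homogenisation heuristic that $C_\eps$ is a damped oscillation \cite[Sections~1.2 and~1.3]{Sch}. To our knowledge no upper bound on the mass was known. The obstacle is that $C_\eps$ is an average of Green's functions of the bi-Laplacian. These have no sign, so one has to exclude cancellations at arbitrarily large distances.

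We prove both predictions by adapting the correction technique of Adams, Kister and Weber \cite{AKW}. In their study of large deviations in $(1+1)$ dimensions they expand over the set of pinning sites and enlarge this set until double zeros split the system into independent parts. Each added site is paid for by a conditional variance, which they bound variationally. In our setting the correction adds all sites outside a ball. This changes the weights far too much to compare partition functions. We use the same one-site identity to show instead that the correction rarely changes the \emph{sample} deep inside the ball (Theorem~\ref{mixing}). Corrections then cut a perturbation series for the Green's function into independent pieces. The outcome is a Dyson equation, which locates the complex singularities of $\widehat C_\eps$. Positive weights, on which the Ornstein--Zernike theory of \cite{CIV} rests, are not needed.

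The results are stated in Section~\ref{results}. Section~\ref{sites} treats the pinning sites and Section~\ref{proofs} proves the main theorems. The deterministic estimates, which do not depend on the probabilistic results, are in Appendices~\ref{AppA} and~\ref{AppB}.

\subsection{Sharp decay of the covariance}\label{results}

\subsubsection{The scales}
Put $\sigma_2=1/(2\pi)$, $\sigma_4=1/(8\pi^2)$ and
\[
g=\int_{[-\pi,\pi]^d}\frac1{\omega(k)}\frac{\dd k}{(2\pi)^d}\quad(d>2s),\qquad g=\frac{\sigma_d}d\,|\log\eps|\quad(d=2s),
\]
\begin{equation}\label{scales}
p=\frac{\eps}{\sqrt{2\pi g}},\qquad\mu=\frac pg,\qquad\ell=\mu^{-1/(2s)},\qquad N=p\,\ell^d .
\end{equation}
To leading order $g$ will be the variance, $p$ the density of pinning sites, and $N$ their number in a cube of side $\ell$. Note that $N\asymp\eps^{1-d/(2s)}$ if $d>2s$ and $N=g$ if $d=2s$. In both cases $N\ge c\log\ell\to\infty$ as $\eps\to0$. Finally, set
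\[
\kappa_0=1\quad(s=1),\qquad\kappa_0=e^{i\pi/4}\quad(s=2),\qquad m_0=\Re\kappa_0 .
\]
Constants $c,C>0$ may change from line to line. They depend only on $d$, $s$ and constants chosen before them, and $\eps$ is always taken small after all constants are fixed. In this notation the earlier results read as follows.

\begin{proposition}[\cite{BV,Sch}]\label{known}
For small $\eps$ one has $c/\ell\le m_\eps(\theta)\le C/\ell$ if $s=1$, and $m_\eps(\theta)\ge c/\ell$ if $s=2$.
\end{proposition}

\subsubsection{Ornstein--Zernike asymptotics and the mass}

\begin{theorem}\label{main}
There are $c,\eps_0>0$ such that for $\eps<\eps_0$ there exist smooth functions $\kappa_\eps,\alpha_\eps\colon\mathbb S^{d-1}\to\mathbb C$, real if $s=1$, with
\[
\kappa_\eps=\kappa_0+O(N^{-c}),\qquad\alpha_\eps=\kappa_0^{(d+1)/2}+O(N^{-c}),
\]
such that, as $|x|\to\infty$ and uniformly in $\theta=x/|x|$,
\begin{equation}\label{OZ}
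C_\eps(x)=\frac{\ell^{2s-d}}{2\,(2\pi|x|/\ell)^{(d-1)/2}}\,\Re\Big[\big(\alpha_\eps(\theta)+O_\eps(|x|^{-1})\big)\,e^{-\kappa_\eps(\theta)|x|/\ell}\Big].
\end{equation}
\end{theorem}

\begin{theorem}\label{masses}
For small $\eps$ and all $\theta$ one has $m_\eps(\theta)=\Re\kappa_\eps(\theta)/\ell=(m_0+O(N^{-c}))/\ell$. In particular, as $\eps\to0$,
\[
m_\eps(\theta)\sim\begin{cases}
2^{-1/2}(2\pi g^3)^{-1/8}\,\eps^{1/4},&s=2,\ d\ge5,\\
2^{5/4}\pi^{5/8}\,\eps^{1/4}|\log\eps|^{-3/8},&s=2,\ d=4,\\
(2\pi g^3)^{-1/4}\,\eps^{1/2},&s=1,\ d\ge3,\\
2^{5/4}\pi^{1/2}\,\eps^{1/2}|\log\eps|^{-3/4},&s=1,\ d=2.
\end{cases}
\]
If $s=2$ and $\eps$ is small, the sequence $C_\eps(\lfloor k\theta\rfloor)$ changes sign infinitely often for every $\theta$.
\end{theorem}

\begin{remark}
(a) Proposition~\ref{density} also gives $C_\eps(0)\sim|\log\eps|/(32\pi^2)$ for $s=2$, $d=4$. The upper and lower bounds on this variance in \cite{Sch} differ by a factor two.

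(b) For $s=2$ we do not decide whether the upper limit in \eqref{mass} is a limit. That depends on how close lattice points come to the zeros of the oscillation.
\end{remark}

\section{The pinning sites}\label{sites}

\subsection{Expansion and coupling}
Write $\En(u,v)=\langle u,Lv\rangle=\langle\nabla^su,\nabla^sv\rangle$, where $\nabla$ denotes forward differences, and $\En(u)=\En(u,u)$. Norms are $\ell^2$ norms or operator norms, and $\|\cdot\|_Q$ is the norm of $\ell^2(Q)$. For $U\colon\Z^d\to[0,\infty]$ let $\En_U(u)=\En(u)+\sum_xU(x)u(x)^2$, with $\infty\cdot0=0$. For $A\subset\Z^d$ the Green's function $G_A^U$ is given by
\begin{equation}\label{var}
\langle f,G_A^Uf\rangle=\sup\big\{\langle f,u\rangle^2/\En_U(u)\colon u\ne0\text{ finitely supported},\ u|_A=0\big\}.
\end{equation}
As a quadratic form it decreases in $A$ and in $U$. We write $G_A=G^0_A$.

A \emph{boundary condition} for $\Lambda$ is a function $U$ which vanishes on $\Lambda$ and is infinite outside a finite set. Let $\gamma^U_\Lambda$ be the measure with Hamiltonian $\frac12\En_U$ and pinning on $\Lambda$ only, and let $\zeta_\Lambda^U$ be the law of its set $A\subset\Lambda$ of pinning sites. The choice $U=\infty\1_{\Lambda^c}$ gives \eqref{model}, and then we write $\zeta_\Lambda$. Given $A$, the field is centred Gaussian with covariance $G_A^U$. Conditioning on the pinning sites outside a subset $B\subset\Lambda$ gives a measure $\gamma_B^{U'}$. As in the correction lemma of \cite{AKW}, the cost of one more site is a Gaussian density at zero:
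\begin{equation}\label{ratio}
\zeta^U_\Lambda(A\cup\{x\})=\eps\,\big(2\pi G_A^U(x,x)\big)^{-1/2}\,\zeta^U_\Lambda(A),\qquad x\in\Lambda\setminus A.
\end{equation}
So, given the other sites, $x$ is pinned with probability $\mathsf p(G^U_{A\setminus\{x\}}(x,x))$, where $\mathsf p(v)=\eps/(\eps+\sqrt{2\pi v})$. This probability increases with $A$, $U$ and $\eps$, and it is at most $C\eps$ by Lemma~\ref{variance}. By the Holley and FKG inequalities \cite{GHM}, $\zeta_\Lambda^U$ is positively associated, and it increases stochastically with $U$ and with the (possibly site-dependent) pinning strengths. This monotonicity was observed in \cite{BV,Sch}.

Attach to the sites independent Poisson clocks on $(-\infty,0]$ with uniform marks in $[0,1]$. In the heat-bath dynamics for $\zeta_\Lambda$, a site is pinned at a ring if its mark is below the conditional probability above, and it is freed otherwise. Almost surely there are arbitrarily early time windows in which all of $\Lambda$ is freed regardless of the past. Hence the dynamics can be run from time $-\infty$. Let $\A^\Lambda$ be the union of $\Lambda^c$ and the state at time $0$. Then:
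\begin{itemize}
\item $\A^\Lambda\cap\Lambda$ has law $\zeta_\Lambda$ and depends only on the clocks and marks in $\Lambda$;
\item as $\Lambda\uparrow\Z^d$, $\A^\Lambda$ decreases to a set $\A$ with translation invariant law;
\item $\A^\Lambda\cap\Lambda$ is contained in the Bernoulli set $\mathscr B$ of sites whose last mark is at most $C\eps$.
\end{itemize}
By \eqref{var} and monotone convergence, $C_\eps(x)=\E G_\A(0,x)$. Integrability is part of Proposition~\ref{density}.

\subsection{Density and the effect of a correction}

\begin{proposition}\label{density}
\begin{enumerate}
\item[(a)] $\P(\A\cap E=\emptyset)\le e^{-cp|E|}$ for all finite $E$, and $\E G_\A(0,0)^2\le Cg^2$.
\item[(b)] $\P(0\in\A)\ge p(1-N^{-c})$, and $\P(x\in\A^\Lambda)\le p(1+N^{-c})$ if $\dist(x,\Lambda^c)\ge\ell/2$.
\item[(c)] $C_\eps(0)=g(1+O(N^{-c}))$.
\end{enumerate}
\end{proposition}

The first bound in (a) is known from \cite{BV,Sch}. We include a short proof because we need one of its steps again.

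A \emph{dyadic cube} is a set $tk+[0,t)^d$ with $k\in\Z^d$ and $t$ a power of two, and $Q^*$ is the cube concentric with $Q$ of three times the side. Dyadic cubes of sides $\ell_1\ll\ell_2\ll\ell_*$ are called \emph{cells}, \emph{blocks} and \emph{tiles}, where
\[
p\ell_1^d\in[K_0,2^dK_0),\qquad\bar n:=p\ell_2^d\in[N^a,2^dN^a),\qquad\ell_*\in(\ell/2,\ell].
\]
Here $K_0$ is a large and $a$ a small constant. Put $\ell_\circ=\eps^{-1/(2d)}$ if $d>2s$ and $\ell_\circ=\eps^{-1/d}g^{-2}$ if $d=2s$.

\begin{definition}\label{gooddef}
A dyadic cube of side at least $\ell_*$ is \emph{dense} for $A$ if $A$ meets at least half of its cells. A point of $A$ is \emph{crowded} if another point of $A$ lies within distance $\ell_\circ$. A block $q$ is \emph{regular} for $A$ if $||A\cap q|-\bar n|\le\bar n^{2/3}$ and $q$ contains at most $\bar n^{2/3}/g$ crowded points. A tile $Q$ is \emph{good} if it is dense for $\A$ and all its blocks are regular for every $A$ with $\A\subset A\subset\A^{Q^*}$. Otherwise it is \emph{bad}.
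\end{definition}

\begin{proposition}\label{good}
Any $k$ distinct tiles are all bad with probability at most $N^{-ck}$.
\end{proposition}

From now on radii are measured in units of $\ell$. We write $d_z(x)=|x-z|/\ell$ and $B(z,r)=\{d_z<r\}$. The \emph{correction} of a set $A$ outside $B(z,r)$ is
\[
A[z,r]=A\cup B(z,r)^c .
\]
The set $\A^{B(z,r)}$ is what the dynamics produces when this correction is imposed at all times.

\begin{theorem}\label{mixing}
There are $c,C_*>0$ such that for all integers $r\ge r_1:=\lceil C_*\log N\rceil$,
\[
\P\big(\A^{B(z,r)}\text{ and }\A^{B(z,r+1)}\text{ differ in }B(z,r/2)\big)\le e^{-cr}.
\]
\end{theorem}

\subsection{Proofs: Pinning sites}

\subsubsection{Density and good tiles}
We use the following counting bound. Suppose a random set misses each union $E$ of cells with probability at most $e^{-c_0p|E|}$. Given disjoint dyadic cubes of total volume $\mathsf V$, the probability that none of them is dense is at most
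\begin{equation}\label{count}
2^{\mathsf V/\ell_1^d}e^{-c_0p\mathsf V/2}\le e^{-c_0p\mathsf V/4},
\end{equation}
provided $K_0$ is large. In every application $c_0$ depends only on $d$ and $s$, and this fixes $K_0$.

\begin{proof}[Proof of Proposition~\ref{density}]
(a) Let $\varrho(\eps)=\P(0\in\A)$. Tilting $\zeta_\Lambda$ by $e^{-t|A\cap E|}$ lowers the pinning strength on $E$ to $\eps e^{-t}$. By monotonicity each site is then still pinned with probability at least $\varrho(\eps e^{-t})$. Integrating the logarithmic derivative in $t$ and letting $\Lambda\uparrow\Z^d$ gives
\begin{equation}\label{laplace}
\E e^{-t|\A\cap E|}\le\exp\Big(-|E|\int_0^t\varrho(\eps e^{-u})\,\dd u\Big).
\end{equation}
Hence $\P(\A\cap E=\emptyset)\le e^{-\tau|E|}$ with $\tau=\int_0^\eps\varrho(u)\,\dd u/u$. Since $\eps\partial_\eps\log Z_{\Lambda,\eps}$ is the expected number of pinning sites, $\tau$ is the limit of $|\Lambda|^{-1}\log(Z_{\Lambda,\eps}/Z_{\Lambda,0})$ along cubes.

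Cut $\Lambda$ into cubes of side $t$, where $pt^d$ is of the order of a large constant. Pin one site in each, in lexicographic order. Each new site is within $Ct$ of an earlier one or of $\Lambda^c$, so its variance is at most $Cg$ by Lemma~\ref{variance}. By \eqref{ratio}, summing over its position gives a factor at least $cpt^d\ge e$. Thus $\tau\ge t^{-d}\ge cp$. The moment bound now follows from Lemma~\ref{variance}.

(b), (c) With probability at least $1-C\eps\ell_\circ^d$, the set $\mathscr B\setminus\{x\}$ has no point within $\ell_\circ$ of $x$. In that case $G_{\A^\Lambda\setminus\{x\}}(x,x)\ge g(1-N^{-c})$ by Lemma~\ref{variance}. As $\eps^2\ell_\circ^d\le pN^{-c}$ and $\P(0\in\A)\le C\eps$, we get the upper bound in (b) and the lower bound in (c).

If $d>2s$, the other two bounds follow from $G_A(0,0)\le g$. Let $d=2s$. By (a) and \eqref{count}, the tile $Q\ni0$ is dense for $\A\setminus\{0\}$ with probability at least $1-e^{-cN}$. Suppose it is. Let $u$ vanish on $\A\setminus\{0\}$ and let $\bar u$ be its mean over $Q$. Lemma~\ref{poincare} gives $\bar u^2\le C\En(u)$. The uniform distribution $\varphi$ on $Q$ satisfies $|1-\hat\varphi(k)|\le C\ell|k|$ and $|\hat\varphi(k)|\le C/(\ell|k|)$, so
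\[
|u(0)-\bar u|^2\le\En(u)\int\frac{|1-\hat\varphi|^2}{\omega}\frac{\dd k}{(2\pi)^d}\le(\sigma_d\log\ell+C)\,\En(u).
\]
Since $\sigma_d\log\ell=g+O(\log g)$, formula \eqref{var} gives $G_{\A\setminus\{0\}}(0,0)\le g+C\sqrt g$. This proves the lower bound in (b). Together with the moment bound in (a) it proves the upper bound in (c).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{good}]
A bad tile $Q$ has one of four defects: (i) it is not dense for $\A$; (ii) a block has too few points of $\A$; (iii) a block has too many points of $\A^{Q^*}$; (iv) a block has too many crowded points of $\mathscr B$. Among $k$ bad tiles at least $k/4$ share a defect, so it suffices to treat each defect separately. A tile contains at most $N$ blocks.

For (i) use \eqref{count}. For (ii) take $t=\bar n^{-1/3}$ in \eqref{laplace} and use Proposition~\ref{density}(b). If $a$ is small, then $k$ given blocks all have too few points with probability at most
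\[
\exp\Big(k\big[t(\bar n-\bar n^{2/3})-\bar n(1-e^{-t})(1-N^{-c})\big]\Big)\le e^{-k\bar n^{1/3}/4}.
\]

Defects (iii) and (iv) depend only on the clocks in $Q^*$, so it suffices to consider one tile. The tilting argument gives $\log\E e^{t|\A^{Q^*}\cap q|}\le\bar n(e^t-1)(1+N^{-c})$ for a block $q\subset Q$. Hence (iii) has probability at most $Ne^{-\bar n^{1/3}/4}$.

If $d=2s$, the expected number of crowded points of $\mathscr B$ in $Q$ is at most $C\eps^2\ell_\circ^d\ell^d\le CN^{-2}$. Let $d>2s$ and suppose a block contains $j$ crowded points. Adding a partner for each gives between $j$ and $2j$ points of $\mathscr B$. They form $\ell_\circ$-connected clusters, each of size at least two and each meeting the block. This has probability at most $C_j(\bar n\eps^{1/2})^{j/2}$, which is below $N^{-2}$ for small $a$ and a large fixed $j$. This settles (iv).
\end{proof}

\subsubsection{Proof of Theorem~\ref{mixing}}
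We use a Dobrushin-type inequality \cite{Do} up to radius of order $\log\ell$, and then an iteration in the spirit of \cite{Si}. Let $B=B(z,r)$ with $1\le r\le(\log\ell)^2$. Call a boundary condition $U$ for $B$ \emph{tame} if $U(x)=\infty$ for some $x$ with $|x-z|\le\ell^2$. Then $G_A^U(x,x)\le Cg$ on $B$, so every site of $B$ is pinned with conditional probability at least $cp$. Let $\partial B$ be the set of sites of $B$ within distance $2$ of $B^c$.

\begin{lemma}\label{short}
For each $q\ge1$ there are $c,C$ such that for all such $B$ and all tame $U$,
\[
\sum_{x\in B(z,r/2)}\big[\zeta_B(x\in A)-\zeta^U_B(x\in A)\big]\le CN^3e^{-cr}+\ell^{-q}.
\]
\end{lemma}

\begin{lemma}\label{cov}
There is a constant $K$ such that for $B=B(z,K\log\ell)$, all tame $U$ and all unit vectors $v$ supported on $\partial B$, one has $\Cov(\phi_z^2,\langle v,\phi\rangle^2)\le\ell^{-d-3}$ under $\gamma_B^U$.
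\end{lemma}

The lemmas are proved after the theorem.

\step{A recursive inequality}
Let $\Lambda\subset\Lambda'$ be finite, and put $\nu=\gamma_{\Lambda'}-\gamma_\Lambda$ and $\Gamma(x)=\nu(\phi_x^2)\ge0$. Fix $x$ and set
\[
B_j=B(x,2^jK\log\ell),\qquad f_j=\phi_x^2\,\1\{\phi\text{ has no zero in }B_j\setminus B_0\}.
\]
We claim that, whenever $B_{j+1}\subset\Lambda$,
\begin{equation}\label{rec}
\nu(f_j)\le\eta_j\sum_{y\in B_j}\Gamma(y)+\nu(f_{j+1}),\qquad\text{where }\sum_{j\ge0}\eta_j|B_j|\,\ell^{2^j}\le\frac12 .
\end{equation}
Let $\xi^-=\A^{\Lambda'}\setminus B_j$ and $\xi^+=\A^\Lambda\setminus B_j\supset\xi^-$. For $t\in[0,\infty]$ put $U_t=\infty\1_{\xi^-}+t\1_{\xi^+\setminus\xi^-}$. Let $F(t)$ and $\Phi(t)$ be the expectations of $f_j$ and of $\|\phi\|_{B_j}^2$ under $\gamma_{B_j}^{U_t}$. Then
\[
\nu(f_j)=\E[F(0)-F(\infty)],\qquad\sum_{y\in B_j}\Gamma(y)=\E[\Phi(0)-\Phi(\infty)].
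\]
Let $E^\pm$ be the event $\xi^\pm\cap B_{j+1}=\emptyset$. Since $E^+\subset E^-$ and $F\ge0$,
\[
\E\big[\1_{E^-}(F(0)-F(\infty))\big]\le\E\big[\1_{E^-}F(0)-\1_{E^+}F(\infty)\big]=\nu(f_{j+1}).
\]
It remains to show that $\Phi'\le0$, and that $-F'\le-\eta_j\Phi'$ outside $E^-$.

Integrate out the field off $B_j$. The quadratic form on $B_j$ becomes a Schur complement, whose $t$-derivative is positive semidefinite and supported on $\partial B_j$. Write this derivative as $\sum_ib_i\,v_i\otimes v_i$, with $b_i\ge0$ and unit vectors $v_i$. Then $-F'=\frac12\sum_ib_i\Cov(f_j,\langle v_i,\phi\rangle^2)$, and likewise for $\Phi$. Conditioning on $A$ and applying the FKG inequality to the two decreasing conditional means, we find
\[
\Cov(\|\phi\|_{B_j}^2,\langle v,\phi\rangle^2)\ge2\,\zeta^{U_t}_{B_j}\big(\|G_A^{U_t}v\|_{B_j}^2\big)\ge2\|L\|^{-2}\,\zeta^{U_t}_{B_j}\big(\|v\|^2_{B_j\setminus A}\big)\ge c.
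\]
Here we used that the inverse of $G_A^{U_t}$ restricted to $B_j\setminus A$ has norm at most $\|L\|$. So $-\Phi'\ge c\sum_ib_i$.

Now assume $E^-$ fails. For $j=0$ each $U_t$ is tame, and Lemma~\ref{cov} allows $\eta_0=C\ell^{-d-3}$. For $j\ge1$ all variances in $B_j$ are at most $Cgj$ by Lemma~\ref{variance}. Each site is then pinned with conditional probability at least $cp/\sqrt j$. Bounding the covariance by the expectation of $f_j\langle v,\phi\rangle^2$, we may take
\[
\eta_j=C(gj)^2|B_j|\exp\big(-cp|B_j|/\sqrt j\big).
\]
As $p|B_j|/\sqrt j\ge c\,2^j(\log\ell)^2$, the claim \eqref{rec} follows.

\step{Conclusion}
Let $\mathsf d(x)=\dist(x,\Lambda^c)/(K\ell)$ and $\mathscr N=\max_{x\in\Lambda}e^{\mathsf d(x)}\Gamma(x)$. If $B_1\not\subset\Lambda$, then $e^{\mathsf d(x)}\Gamma(x)\le Cg\ell^2$. Otherwise let $k\ge1$ be maximal with $B_k\subset\Lambda$. Proposition~\ref{density}(a) gives
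\[
e^{\mathsf d(x)}\nu(f_k)\le\ell^{2^{k+1}}Cg\,e^{-cp|B_k|}\le1.
\]
For $y\in B_j$ we have $e^{\mathsf d(x)}\le\ell^{2^j}e^{\mathsf d(y)}$. Summing \eqref{rec} over $j<k$ thus gives $e^{\mathsf d(x)}\Gamma(x)\le\mathscr N/2+1$. Hence $\mathscr N\le Cg\ell^2$.

A free site has variance at least $c$, so $\P(x\in\A^\Lambda\setminus\A^{\Lambda'})\le C\Gamma(x)$. Take $\Lambda=B(z,r)$ and $\Lambda'=B(z,r+1)$. The probability in the theorem is at most $Cg\ell^{d+2}r^de^{-r/(2K)}$. This is below $e^{-r/(4K)}$ for $r\ge K'\log\ell$, with a suitable constant $K'$. For $r\le K'\log\ell$, the law $\zeta_{\Lambda'}$ restricted to $\Lambda$ is a mixture of laws with tame boundary conditions. Lemma~\ref{short} with $q=1$ then bounds the probability by $CN^3e^{-cr}+e^{-r/K'}$. Choosing $C_*$ large completes the proof.\qed

\begin{proof}[Proof of Lemma~\ref{short}]
Couple $A^-\sim\zeta_B^U$ and $A^+\sim\zeta_B$ so that $A^-\subset A^+$. Put $G^-=G^U_{A^-}$ and $G^+=G_{A^+\cup B^c}$. For a power of two $M$, let $\Omega$ be the event that all dyadic cubes of side $M\ell_*$ in $B$ are dense for $A^-$ and, if $d=2s$, that $|A^+|\le\ell^{1/4}$. When $d=2s$, $|A^+|$ is dominated by a binomial variable whose mean is at most a power of $\log\ell$. By \eqref{count} and $N\ge c\log\ell$ we can therefore fix $M=M(q)$ so that $2|B|\,\P(\Omega^c)\le\ell^{-q}$.

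Note that $\eps g\ell^d\le CN^3$, so the claim is trivial for bounded $r$. We may thus assume that the cubes above cover $B(z,7r/8)$. Let $B'=B(z,3r/4)$ and $\mathscr D=(A^+\setminus A^-)\cap B'$.

By \eqref{ratio}, $\P(x\in A^\pm)=\eps\,\E[\1_{x\notin A^\pm}(2\pi G^\pm(x,x))^{-1/2}]$. Subtracting, we get for $x\in B'$
\begin{equation}\label{dob}
\P(x\in\mathscr D)\le\E\big[\1_\Omega\,b(x)\,(G^--G^+)(x,x)\big]+\P(\Omega^c),\qquad b(x)=\eps\1_{x\notin A^+}G^+(x,x)^{-3/2}.
\end{equation}
By Lemma~\ref{variance}, $b\le C\eps$ everywhere, and on $\Omega$ we have $b\le C\mu$ outside an exceptional set. This set is empty if $d>2s$. If $d=2s$ it consists of the at most $C\ell^{(d+1)/4}$ sites within $\ell^{1/4}$ of $A^+$.

Correct $A^-$ outside $B'$, and then add the points $y\in\mathscr D$ one at a time. Adding $y$ lowers the Green's function by $h_y\otimes h_y$, with $h_y$ as in Lemma~\ref{onepin}, and the final Green's function lies below $G^+$. On $\Omega$, Lemma~\ref{weights}(b) therefore gives
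\[
(G^--G^+)(x,x)\le Cg\,e^{-c(3r/4-d_z(x))}+\sum_{y\in\mathscr D}h_y(x)^2 .
\]
Let $w=e^{-c'(d_z-r/2)_+}$ with $c'$ small, so that $w(x)\le w(y)e^{c'd_y(x)}$. On $\Omega$, Lemma~\ref{onepin} gives
\[
\sum_{x\in B'}w(x)b(x)h_y(x)^2\le\big(o(1)+\1_{d=2s}\,C\eps g\ell^{(d+1)/4}\big)w(y)\le\tfrac12w(y).
\]
Summing \eqref{dob}, the quantity $\mathscr M=\sum_{x\in B'}w(x)\P(x\in\mathscr D)$ satisfies
\[
\mathscr M\le\tfrac12\mathscr M+C\eps g|B|e^{-c'r/4}+\tfrac12\ell^{-q}.
\]
Since $w=1$ on $B(z,r/2)$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{cov}]
Let $r=K\log\ell$ and $q=3d+6$, and let $M$ and $\Omega$ be as in the last proof. The covariance equals
\[
2\,\zeta_B^U\big((G_A^Uv)(z)^2\big)+\Cov_{\zeta_B^U}\big(G_A^U(z,z),\langle v,G_A^Uv\rangle\big),
\]
and both arguments of the last covariance are at most $\ell^{d+1}$. On $\Omega$, Lemma~\ref{weights}(b) allows us to replace them by $G_{A[z,r/4]}(z,z)$ and $\langle v,G^U_{A\cup B(z,r/2)}v\rangle$, with relative errors $Ce^{-cr}$. Moreover $G_{A[z,r/4]}v=0$, so the Cauchy--Schwarz inequality for the form $G_A^U-G_{A[z,r/4]}$ gives $(G^U_Av)(z)^2\le C\ell^{2d+2}e^{-cr}$ on $\Omega$.

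The two new functions depend only on $A\cap B(z,r/4)$ and on $A\setminus B(z,r/2)$, respectively. By Lemma~\ref{short} and monotone coupling, the conditional law of the first set given the second is within total variation distance $CN^3e^{-cr}+\ell^{-q}$ of a fixed law. So the covariance is at most $C\ell^{2d+2}(N^3e^{-cr}+\ell^{-q})$. Now take $K$ large.
\end{proof}

\section{Proofs: Decay of the covariance}\label{proofs}

Let $\lambda=\lambda_0\mu$, with the constant $\lambda_0$ of Lemma~\ref{local}. Define
\[
S_A=\lambda G_A^{\lambda},\qquad\bar S=\lambda(L+\mu+\lambda)^{-1},\qquad V_A=S_A-\bar S,\qquad\G=(1-\bar S)^{-1}=1+\lambda(L+\mu)^{-1}.
\]
Both main theorems follow from the next statement. Its point is that the tube extends beyond the nearest singularities of $\widehat\G$.

\begin{proposition}[Dyson equation]\label{dyson}
There are $\eta_0,c>0$ and real convolution operators $\Pi,\Xi$, whose symbols are holomorphic and $O(N^{-c})$ in the tube $|\Im k|<(m_0+\eta_0)/\ell$, such that
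\[
\delta_0+\lambda C_\eps=(1+\Xi)(1-\bar S-\Pi)^{-1}\delta_0 .
\]
\end{proposition}

We first locate those singularities. For bounded $\Im\xi$, the function $\ell^{2s}\omega(\xi/\ell)$ equals $(\xi\cdot\xi)^s+O(\ell^{-2})$ locally uniformly. Its modulus is at least $c|\xi|^{2s}$ when $\Re\xi\in[-\pi\ell,\pi\ell]^d$ is large. Write $\xi=w\theta+u$ with $\Im w\ge0$ and real $u\perp\theta$. The zeros of $(\xi\cdot\xi)^s+1$ are
\begin{equation}\label{roots}
w_\kappa(u)=i(\kappa^2+u\cdot u)^{1/2},\quad\kappa\in\{\kappa_0,\bar\kappa_0\},\qquad\text{and}\qquad\Im w_\kappa(u)\ge m_0+c\min(|u|^2,|u|).
\end{equation}
Let $\chi_z=\1_{B(z,1)}$ and $\sum'_z=|B(0,1)|^{-1}\sum_{z\in\Z^d}$, so that $\sum'_z\chi_z=1$. Conjugating $\G$ by exponentials and using \eqref{roots}, we get for every $\eta>0$
\begin{equation}\label{free}
\|\chi_y\G\chi_z\|\le C_\eta\,e^{-(m_0-\eta)d_z(y)}.
\end{equation}

\subsection{Proof of the Dyson equation}

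\step{Expansion}
The series in powers of $V_\A\G$ need not converge, because $\A$ has large holes. We remedy this by solving the equation exactly in a ball around each vertex. Let $c_1\in(0,1]$ and $c_2>0$ be the constants of Lemma~\ref{radii}, and put $\rho_0=\lceil c_2\log N\rceil\le r_1/3$. Set
\[
P_{z,r}=(1-S_{A[z,r]})^{-1}=1+\lambda G_{A[z,r]}.
\]
The Poincar\'e inequality for functions supported in a ball gives $\|P_{z,r}\|\le Cr^{2s}$. Let $\rho=\rho_z(A)$ be the least integer $r\ge\rho_0$ with
\begin{equation}\label{stop}
\|\1_{B(z,r/2)^c}P_{z,r}\,e^{-d_z}\|\le e^{-c_1r}.
\end{equation}
This condition depends only on $A\cap B(z,r)$. Define
\[
Y_z(A)=P_{z,\rho}V_A\chi_z,\qquad W_z(A)=(S_A-S_{A[z,\rho]})Y_z(A),
\]
so that
\begin{equation}\label{identity}
(1-S_A)Y_z=V_A\chi_z-W_z .
\end{equation}
We split these operators by further corrections. Put $W_{z,r_1}(A)=W_z(A[z,r_1])$ and, for $n>r_1$, $W_{z,n}(A)=W_z(A[z,n])-W_z(A[z,n-1])$. Define $Y_{z,n}$ in the same way. These pieces depend only on $A\cap B(z,n)$.

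Let $\mathscr F_z$ be the family of sets $A$ with $\A\subset A\subset\A^{B(z,r_1)}$. It contains $\A^{B(z,r)}$ for $r\ge r_1$, and it is stable under $A\mapsto A[z,n]$ for $n\ge r_1$.

\step{Key lemmas}
The next two lemmas are proved at the end of this subsection. Below, $|I|$ denotes the Lebesgue measure of a subset $I$ of the line.

\begin{lemma}\label{radii}
One can choose $c_1,c_2$ and random integers $R_z\in\{0\}\cup[\rho_0,\infty)$ so that:
\begin{enumerate}
\item[(a)] For all $A\in\mathscr F_z$ one has $\rho_z(A)\le\max(\rho_0,R_z)$, and $\|V_A\chi_z\|\le Ce^{-32\rho_0}$ if $R_z=0$.
\item[(b)] Let $z_1,\dots,z_k\in\Z^d$, let $\mathsf e$ be a unit vector and let $t_i=\mathsf e\cdot z_i/\ell$. Then $I=\bigcup_i[t_i-R_{z_i},t_i+R_{z_i}]$ satisfies $\E e^{14|I|}\le2^k$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{vertex}
There are $c>0$ and $\delta=N^{-c'}$ such that for $A\in\mathscr F_z$ the pieces sum to $W_z$ and $Y_z$ and, with $D=d_z(y)$,
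\begin{align}
\|\chi_yW_{z,n}\|&\le\delta\,e^{-c(n-r_1)-cD-3(D-R_z)_+},\label{Wb}\\
\|\chi_yW_{z,n}\|+\|\chi_yY_{z,n}\|&\le\delta\,e^{-c(n-r_1)-3D+10R_z}.\label{Yb}
\end{align}
\end{lemma}

\step{Reduction to cumulants}
Take $A=\A$, $W=\sum'_zW_z$ and $Y=\sum'_zY_z$. By \eqref{Wb} and \eqref{free}, $W\G$ has norm at most $C\delta$ on $\ell^2$ with a weight $e^{cd_0}$, for every realisation. By \eqref{Yb} and Lemma~\ref{radii}(b), the series
\[
u=(1+Y)\sum_{k\ge0}(\G W)^k\G\delta_0
\]
converges absolutely in $L^1(\P;\ell^2)$. It still does so when $W$ and $Y$ are expanded into their pieces.

From \eqref{identity} and $(1-S_\A)\G=1-V_\A\G$ we get $(1-S_\A)(1+Y)\G=1-W\G$. Hence $(1-S_\A)u=\delta_0$. The function $v=G_\A^\lambda u=(u-\delta_0)/\lambda$ lies in $\ell^2$, vanishes on $\A$, and solves $Lv=\delta_0$ off $\A$. By \eqref{var} it equals $G_\A(\cdot,0)$. Therefore $\E u=\delta_0+\lambda C_\eps$.

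For random operators $X_1,\dots,X_k$ consider the Boolean cumulant \cite{SW}
\[
\K(X_1,\dots,X_k)=\sum_{\mathscr P}(-1)^{|\mathscr P|-1}\prod_{b\in\mathscr P}\E\Big[\prod_{i\in b}X_i\Big].
\]
Here $\mathscr P$ runs over the $2^{k-1}$ partitions of $\{1,\dots,k\}$ into intervals, and all products keep the order. Similar series describe averaged Green's functions in \cite{Bo}. By inclusion-exclusion over the cut points, $\E[X_1\cdots X_k]=\sum_{\mathscr P}\prod_{b\in\mathscr P}\K((X_i)_{i\in b})$. If $(X_1,\dots,X_j)$ is independent of $(X_{j+1},\dots,X_k)$, then $\K=0$, because partitions with and without a cut at $j$ cancel. Set
\[
\Pi=\sum_{k\ge1}\K(W,\G W,\dots,\G W),\qquad\Xi=\sum_{k\ge1}\K(Y,\G W,\dots,\G W),
\]
where the $k$th terms have $k$ arguments. These operators are real and translation invariant. Subject to the absolute convergence shown next,
\[
\E u=(1+\Xi)\sum_{j\ge0}(\G\Pi)^j\G\delta_0=(1+\Xi)(1-\bar S-\Pi)^{-1}\delta_0 .
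\]

\step{Cutting a cumulant by corrections}
Fix $z_0,\dots,z_k$ and $n_1,\dots,n_k\ge r_1$. Let $X_1$ be $W_{z_1,n_1}$ or $Y_{z_1,n_1}$, and let $X_i=\G W_{z_i,n_i}$ for $i\ge2$. Put $D_i=|z_i-z_{i-1}|/\ell$ and $\mathsf D=|z_k-z_0|/\ell$. Choose a unit vector $\mathsf e$ such that the numbers $t_i=\mathsf e\cdot z_i/\ell$ satisfy $t_k-t_0=\mathsf D$.

Let $\vartheta,\eta>0$ be small and $m_1=m_0-3\eta$. Combining \eqref{free} with \eqref{Wb} gives
\[
\|\chi_y\G W_{z,n}\|\le C_\eta\delta\,e^{-c(n-r_1)-\eta D-m_1(D-R_z)_+},\qquad D=d_z(y).
\]
Also $X_i=X_i\chi_{z_i}$. So, if each $X_i$ is evaluated at any set in $\mathscr F_{z_i}$, then by \eqref{Yb}
\begin{equation}\label{prod}
\|\chi_{z_0}X_1\cdots X_k\|\le\Theta\exp\Big(10R_{z_1}-m_1\Big[2D_1+\sum_{i\ge2}(D_i-R_{z_i})_+\Big]\Big),
\end{equation}
where $\Theta=\prod_{i=1}^kC_\eta\delta\,e^{-c(n_i-r_1)-\eta D_i}$.

A \emph{gap} is a non-empty interval $(\max_{1\le i\le j}t_i,\min_{i>j}t_i)$ with $1\le j<k$. The gaps are disjoint, and we denote their union by $\mathsf G$. Consider a level $t\in(t_0,t_k)$ different from all $t_i$. At least one step $t_{i-1}\to t_i$ crosses it. If only one does and $i\ge2$, then $t\in\mathsf G$. Furthermore $(D_i-R_{z_i})_+$ is at least the length of the part of the $i$th step outside $I$. The square bracket in \eqref{prod} is therefore at least $(1+\vartheta)(\mathsf D-|I|)-\vartheta|\mathsf G|$. Since $2R_{z_1}\le|I|$ and $m_1\le1$,
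\begin{equation}\label{prod2}
\|\chi_{z_0}X_1\cdots X_k\|\le\Theta\,e^{-m_1(1+\vartheta)\mathsf D+7|I|+\vartheta|\mathsf G|}.
\end{equation}

It remains to pay for the gaps. Call the midpoint of a gap of length at least $2r_1$ a \emph{wall}. For a set $\sigma$ of walls let $r_i(\sigma)=\lfloor\dist(t_i,\sigma)\rfloor\ge r_1$, and let $X_i^\sigma$ be $X_i$ evaluated at $\A^{B(z_i,r_i(\sigma))}$. For $\sigma=\emptyset$ this set is $\A$. If $\sigma\ne\emptyset$, the operators on the two sides of a wall in $\sigma$ use disjoint sets of clocks, so their cumulant vanishes. Hence
\begin{equation}\label{alt}
\K(X_1,\dots,X_k)=\sum_\sigma(-1)^{|\sigma|}\K(X_1^\sigma,\dots,X_k^\sigma).
\end{equation}

Let $R'_z$ be the least integer $r\ge r_1$ such that the event in Theorem~\ref{mixing} fails for all radii from $r$ on. Put $\mathsf R_i=\max(2n_i,R'_{z_i})$. For $r\ge\mathsf R_i$ the sets $\A^{B(z_i,r)}$ and $\A$ agree on $B(z_i,n_i)$.

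For each partition $\mathscr P$, write the product of expectations in \eqref{alt} as a single expectation, using an independent copy of the clocks for each interval of $\mathscr P$. The radii of $z_i$ refer to the copy containing $i$. Suppose some wall has distance at least $\mathsf R_i$ from $t_i$ for every $i$. Adding this wall to $\sigma$ changes no $X_i^\sigma$, so the alternating sum vanishes pointwise.

Otherwise $\bigcup_i[t_i-\mathsf R_i,t_i+\mathsf R_i]$ contains every wall, and so it covers at least half of each long gap. It covers each short gap entirely, as $\mathsf R_i\ge2r_1$. In this case
\begin{equation}\label{gaps}
|\mathsf G|\le8\sum_in_i+2|J|,\qquad J=\bigcup_i[t_i-R'_{z_i},t_i+R'_{z_i}].
\end{equation}
By the Vitali covering lemma, $|J|\le6\sum R'_{z_i}$, where the sum runs over a subfamily of disjoint intervals. For $r>r_1$ the event $\{R_z'=r\}$ is contained in an event which is determined by the clocks in $B(z,r)$ and has probability at most $e^{-c(r-1)}$. Disjoint intervals correspond to disjoint balls. Summing over subfamilies and radii gives, for small $\vartheta$,
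\begin{equation}\label{Jb}
\E e^{4\vartheta|J|}\le\Big(1+e^{24\vartheta r_1}+\sum_{r>r_1}e^{24\vartheta r-c(r-1)}\Big)^k\le(3e^{24\vartheta r_1})^k .
\end{equation}

\step{Conclusion}
Both \eqref{Jb} and Lemma~\ref{radii}(b) remain true with independent copies, because Lebesgue measure is subadditive. There are at most $4^k$ pairs $(\mathscr P,\sigma)$. By \eqref{prod2}--\eqref{Jb} and the Cauchy--Schwarz inequality,
\[
\|\chi_{z_0}\K(X_1,\dots,X_k)\|\le e^{-m_1(1+\vartheta)\mathsf D}\prod_{i=1}^kC_\eta\delta\,e^{12\vartheta r_1+8\vartheta n_i-c(n_i-r_1)-\eta D_i}.
\]
Recall that $r_1=\lceil C_*\log N\rceil$ and $\delta=N^{-c'}$. Fix $\vartheta$ so small that the sum of the $i$th factor over $n_i$ is at most $C_\eta\delta^{1/2}e^{-\eta D_i}$. Then fix $\eta$ so small that $\eta_0:=m_1(1+\vartheta)-m_0>0$. Summing over the $z_i$ and applying Schur's test, we obtain for all $b\in\mathbb R^d$ with $|b|\le(m_0+\eta_0)/\ell$
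\[
\|e^{b\cdot x}\Pi e^{-b\cdot x}\|+\|e^{b\cdot x}\Xi e^{-b\cdot x}\|\le\sum_{k\ge1}(C\delta^{1/2})^k=O(N^{-c}).
\]
This proves Proposition~\ref{dyson}.\qed

\begin{proof}[Proof of Lemma~\ref{radii}]
Call a tile \emph{clean} if all tiles in the concentric cube of side $5\ell_*$ are good. A \emph{path} is a sequence of distinct tiles which starts at the tile containing $z$ and in which consecutive tiles touch. Fix $b>0$ so small that, for large $r$, paths of $\lceil br\rceil$ tiles lie in $B(z,r/4)$ together with these concentric cubes. Let $H_r$ be the event that some such path has fewer than half of its tiles clean. Put $R_z=0$ if all tiles meeting $B(z,2\rho_0)$ are good; in this case $H_{\rho_0}$ fails. Otherwise let $R_z$ be the least $r\ge\rho_0$ for which $H_r$ fails.

(a) Suppose $H_r$ fails. Give each tile the minimal number of clean tiles on a path ending there, truncated at $r$. On touching tiles these numbers differ by at most one, and they are equal unless one of the two tiles is clean. Mollify at scale $\ell_*/4$ and divide by a constant. The resulting function $\psi$ is slow in the sense of Lemma~\ref{weights}, with $T=\ell_*$ and $\mathsf X$ the union of the good tiles. It satisfies $\psi\ge cr$ outside $B(z,r/2)$. For a small fixed $\beta>0$ it also satisfies $\beta\psi\le1+d_z$.

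Let $A\supset\A$ and $u=G_{A[z,r]}f$. Lemma~\ref{weights}(a) gives
\[
c(r\ell)^{-2s}\|e^{\beta\psi}u\|^2\le\En(e^{\beta\psi}u)\le2\|e^{\beta\psi}u\|\,\|e^{\beta\psi}f\|.
\]
So the norm in \eqref{stop} is at most $e^{-r/2}+Cr^{2s}e^{-cr}$. This is below $e^{-c_1r}$ for a suitable $c_1$ which does not depend on $c_2$. The first claim follows.

Now let $R_z=0$ and $A\in\mathscr F_z$. Each tile $Q$ meeting $B(z,2\rho_0)$ has $Q^*\subset B(z,r_1)$, so its blocks are regular for $A$. In every other block replace $A$ by $\lfloor\bar n\rfloor$ points which are farther than $\ell_\circ$ from each other and from the complement of the block. This is possible because $p\ell_\circ^d\to0$. Proposition~\ref{homog} applies to the new set. With Lemma~\ref{local} it gives $\|V_A\chi_z\|\le CN^{-a/3}+Ce^{-32\rho_0}$. So it suffices to take $c_2\le a/96$.

(b) On $\{R_z=r\}$ with $r>0$, one of at most $C^r$ deterministic families of tiles in $B(z,3r)$ is entirely bad. For $r=\rho_0$ these families are single tiles. For $r>\rho_0$ they have at least $cr$ members, since $H_{r-1}$ occurs. Choose $c_2$ small. Proposition~\ref{good} then gives
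\[
\P(R_{z_i}=n_i\text{ for all }i)\le\prod_ie^{-300n_i}
\]
whenever $n_i\ge\rho_0$ and the balls $B(z_i,3n_i)$ are disjoint. The same count shows $R_z<\infty$ almost surely. Apply the Vitali lemma to the intervals $[t_i-3R_{z_i},t_i+3R_{z_i}]$. It gives $|I|\le18\sum R_{z_i}$, summed over a disjoint subfamily. Hence $\E e^{14|I|}\le(1+\sum_{r\ge1}e^{-48r})^k\le2^k$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{vertex}]
By Lemma~\ref{local}, $\|e^{16d_z}V_A\chi_z\|\le C$. Multiplication by a function of $\psi=(d_z-\rho)_+$ commutes with $P_{z,\rho}$. So for $0\le b\le16$,
\begin{equation}\label{v1}
\|e^{b\psi}Y_z\|+\|e^{b\psi}W_z\|\le C\rho^{2s}\|e^{bd_z}V_A\chi_z\|\le C\rho^{2s}.
\end{equation}
Lemma~\ref{local} also gives $\|(S_A-S_{A[z,\rho]})\1_{B(z,\rho/2)}\|\le Ce^{-8\rho}$. With \eqref{stop} this yields
\begin{equation}\label{v2}
\|W_z\|\le Ce^{-c_1\rho}.
\end{equation}
If $R_z>0$, then $\rho_0\le\rho\le R_z$. The geometric mean of \eqref{v1} and \eqref{v2}, and \eqref{v1} itself, give
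\begin{equation}\label{v3}
\|\chi_yW_z\|\le Ce^{-c\rho_0-cD-7(D-R_z)_+},\qquad\|\chi_yY_z\|\le Ce^{17R_z-16D}.
\end{equation}
If $R_z=0$, then $\rho=\rho_0$. Lemma~\ref{radii}(a) and the Cauchy--Schwarz inequality give $\|e^{8d_z}V_A\chi_z\|\le Ce^{-16\rho_0}$. So \eqref{v1} with $b=8$ gives
\begin{equation}\label{v4}
\|\chi_yW_z\|+\|\chi_yY_z\|\le Ce^{-7\rho_0-8D}.
\end{equation}

Next let $A,A'\in\mathscr F_z$ agree on $B(z,n)$. We claim that
\begin{equation}\label{v5}
\|W_z(A)-W_z(A')\|\le Ce^{-cn},\qquad\|Y_z(A)-Y_z(A')\|\le Ce^{\max(\rho_0,R_z)-cn}.
\end{equation}
If both radii $\rho_z$ exceed $n/2$, this follows from \eqref{v2} and \eqref{v1}. Otherwise the radii coincide, and so do the operators $P_{z,\rho}$ and $S_{A[z,\rho]}$. Both differences are then bounded by $C\rho^{2s}e^{16\rho}\|(S_A-S_{A'})e^{-16d_z}\|\le Ce^{-7n}$.

By \eqref{v5} the telescoping sums converge to $W_z$ and $Y_z$. For $n=r_1$ the bounds \eqref{Wb} and \eqref{Yb} follow from \eqref{v3} and \eqref{v4}. For $n>r_1$ take the geometric mean of these with \eqref{v5}. When $R_z>0$, the factor $\delta$ for $Y$ comes from $1\le e^{R_z-\rho_0}$.
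\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $x\ne0$, $X=|x|/\ell$, and let $F_\eps(\xi)$ be the symbol of $1-\bar S-\Pi$ at $\xi/\ell$. By Proposition~\ref{dyson},
\begin{equation}\label{fourier}
\lambda C_\eps(x)=\frac1{(2\pi\ell)^d}\int_{[-\pi\ell,\pi\ell]^d}e^{iX\theta\cdot\xi}\,\frac{1+\widehat\Xi(\xi/\ell)}{F_\eps(\xi)}\,\dd\xi .
\end{equation}
In the tube $|\Im\xi|<m_0+\eta_0$ we have $|F_\eps|\ge\frac12$ for $|\Re\xi|\ge C$. Locally uniformly in the tube,
\[
F_\eps=F+O(N^{-c}),\qquad F(\xi)=\frac{(\xi\cdot\xi)^s+1}{(\xi\cdot\xi)^s+1+\lambda_0}.
\]
Write $\xi=w\theta+u$ and fix a small $\beta>0$. Consider the zeros of $F_\eps$ with real $u$ and $0\le\Im w\le m_0+2\beta$. By \eqref{roots} and Rouch\'e's theorem they are simple in $w$, they have $|u|\le C\sqrt\beta$, and they lie on $s$ graphs $w=w^\eps_\kappa(u)$. The functions $w_\kappa^\eps=w_\kappa+O(N^{-c})$ are holomorphic for complex $|u|<2C\sqrt\beta$.

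The function $1/|F_\eps|$ is locally integrable in $(\Re w,\Im w)$, uniformly in $u$ and $\theta$. So there is a height $h\in[m_0+\beta,m_0+2\beta]$ with $\int|F_\eps(\xi+ih\theta)|^{-1}\dd\xi\le C\ell^d$. On almost every line parallel to $\theta$, move the contour in \eqref{fourier} to $\Im w=h$. After integration over $u$, the vertical sides over opposite faces of the cube cancel by periodicity. The integral in \eqref{fourier} thus equals
\[
\sum_\kappa\int_{\Im w^\eps_\kappa(u)<h}e^{iXw_\kappa^\eps(u)}\,2\pi i\,\frac{1+\widehat\Xi(\xi/\ell)}{\partial_wF_\eps(\xi)}\bigg|_{w=w^\eps_\kappa(u)}\dd u+O_\eps\big(e^{-(m_0+\beta)X}\big).
\]

Each domain of integration contains a ball $|u|\le b=c\sqrt\beta$, and $\Im w_\kappa^\eps\ge m_0+cb^2$ outside this ball. In the corresponding complex ball, $w_\kappa^\eps$ has exactly one critical point $u_*$, and $u_*=O(N^{-c})$. Translate the real ball by $u_*$. The boundary terms again have $\Im w_\kappa^\eps\ge m_0+cb^2$. The Hessian of $-iw_\kappa$ at $0$ is $\kappa^{-1}$ times the identity, and $\Re\kappa^{-1}>0$. Hence
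\[
\Im\big(w_\kappa^\eps(u_*+u)-w_\kappa^\eps(u_*)\big)\ge c|u|^2\qquad\text{for real }|u|\le b,
\]
and Laplace's method applies. At $(w,u)=(i\kappa,0)$ one computes $2\pi i/\partial_wF=\pi\kappa\lambda_0/s$. The term belonging to $\kappa$ is therefore
\[
\Big(\frac{\pi\kappa\lambda_0}s+O(N^{-c})+O_\eps(X^{-1})\Big)\Big(\frac{2\pi\kappa}X\Big)^{(d-1)/2}e^{iXw_\kappa^\eps(u_*)},
\]
where the term $O(N^{-c})$ does not depend on $X$.

All kernels are real, so $F_\eps(-\bar\xi)=\overline{F_\eps(\xi)}$, and the same holds for $\widehat\Xi$. Thus the single term for $s=1$ is real, and the two terms for $s=2$ are conjugate. With $\kappa_\eps(\theta)=-iw^\eps_{\kappa_0}(u_*)$ and $\lambda=\lambda_0\ell^{-2s}$ we obtain \eqref{OZ}. The zero and the critical point are non-degenerate uniformly in $\eps$ and $\theta$. By the implicit function theorem, $\kappa_\eps$ and $\alpha_\eps$ are smooth, with first derivatives bounded uniformly in $\eps$.
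\end{proof}

\begin{proof}[Proof of Theorem~\ref{masses}]
The function $x\mapsto\kappa_\eps(x/|x|)|x|/\ell$ is Lipschitz with constant $C/\ell$. At $x_k=\lfloor k\theta\rfloor$ it therefore equals $k\kappa_\eps(\theta)/\ell+O(1)$. For $s=1$ the formula for $m_\eps$ now follows from \eqref{OZ}.

For $s=2$, the argument of the leading term in \eqref{OZ} at $x_k$ tends to $-\infty$, in steps of size at most $C/\ell+o(1)$. Its cosine is thus above $\frac12$ infinitely often and below $-\frac12$ infinitely often. This gives both the formula for $m_\eps$ and the sign changes. The explicit constants follow from \eqref{scales}.
\end{proof}

\appendix

\section{Energy estimates}\label{AppA}

We say that $(A,U)$ satisfies $\mathrm P(\mathsf X,T)$ if, for all $u$ of finite energy which vanish on $A$,
\[
\sum_{j<s}T^{-2(s-j)}\|\nabla^ju\|^2_{\mathsf X}\le C\,\En_U(u).
\]
By Plancherel's theorem, $\mathrm P(\Z^d,T)$ holds if $U\ge T^{-2s}$. A bounded function $\psi$ is \emph{slow} if $|\nabla^j\psi|\le T^{-j}$ for $1\le j\le s$, and $\nabla\psi=0$ within distance $4$ of $\mathsf X^c$. The first lemma is an Agmon estimate \cite{Ag}. Hole-filling arguments with cut-offs adapted to the pinning sites play the same role in \cite{BCK17,Sch}.

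\begin{lemma}\label{weights}
Assume $\mathrm P(\mathsf X,T)$ with $T\ge1$. There is $\beta_0>0$ such that the following hold.
\begin{enumerate}
\item[(a)] If $\psi$ is slow, $|\beta|\le\beta_0$ and $u|_A=0$, then
\[
\En_U(e^{\beta\psi}u)\le2\,\En_U(u,e^{2\beta\psi}u),\qquad\En_U(\psi u)\le C(1+\|\psi\|_\infty^2)\,\En_U(u).
\]
\item[(b)] Suppose $G_A^U$ is bounded, and $\mathsf X$ contains a round annulus of width $bT$ which separates the support of $f$ from a set $E$. Then $0\le\langle f,(G^U_A-G^U_{A\cup E})f\rangle\le Ce^{-cb}\langle f,G_A^Uf\rangle$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $v=e^{\beta\psi}u$. By the discrete Leibniz rule, $e^{\mp\beta\psi}\nabla^s(e^{\pm\beta\psi}v)=\nabla^sv+\mathscr R_\pm$. Here $\mathscr R_\pm$ is a sum of shifts of $\nabla^jv$, $j<s$, evaluated in $\mathsf X$, with coefficients $O(|\beta|T^{j-s})$. So $\|\mathscr R_\pm\|^2\le C\beta^2\En_U(v)$, and $\En_U(e^{-\beta\psi}v,e^{\beta\psi}v)\ge(1-C|\beta|)\En_U(v)$. The second bound follows from the Leibniz rule in the same way.

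(b) We may assume $b$ is large. Let $u=G_A^Uf$. Choose a slow $\psi$ which vanishes on the side of $f$, and equals $cb$ on the half of the annulus facing $E$ and beyond. By (a), $\En_U(e^{\beta_0\psi}u)\le2\langle f,u\rangle$. Let $\eta$ be a slow cut-off which rises from $0$ to $1$ within that half, so that $\eta=1$ on $E$. The function $G^U_{A\cup E}f$ is the $\En_U$-orthogonal projection of $u$ onto the functions vanishing on $A\cup E$. So the difference to be bounded is at most
\[
\En_U(\eta u)=e^{-2\beta_0cb}\,\En_U(\eta e^{\beta_0\psi}u)\le Ce^{-2\beta_0cb}\langle f,u\rangle.\qedhere
\]
\end{proof}

\begin{lemma}\label{local}
If the constant $\lambda_0$ is large, then $\|e^\psi S_Ae^{-\psi}\|+\|e^\psi\bar Se^{-\psi}\|\le C$ for all $A$ and all $\psi$ with Lipschitz constant at most $16/\ell$. If $A$ and $A'$ agree on $B(z,r)$, then $\|(S_A-S_{A'})e^{-16d_z}\|\le Ce^{-16r}$.
\end{lemma}

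\begin{proof}
Let $T=\lambda^{-1/(2s)}$. By truncation we may assume $\psi$ is bounded. Mollifying $\psi$ at scale $T$ changes it by $O(1)$ and makes it $CT/\ell$ times a slow function. For large $\lambda_0$ we have $CT/\ell\le\beta_0$. Lemma~\ref{weights}(a) then gives, for $u=G_A^\lambda f$,
\[
\lambda\|e^\psi u\|^2\le\En_\lambda(e^\psi u)\le C\lambda^{-1}\|e^\psi f\|^2 .
\]
The same argument applies to $\bar S$.

For the second claim it suffices to treat $A'=A[z,r]$ and $r\ge2$. Let $\psi$ be the mollification of $16\min(d_z,r)$. Let $\eta$ be a smooth cut-off which is $0$ on $B(z,r-1)$ and $1$ off $B(z,r)$. Then $e^{16r}\eta e^{-\psi}$ is bounded by $C$ and is a bounded multiple of a slow function. By orthogonal projection,
\[
\En_\lambda(u-G_{A'}^\lambda f)\le\En_\lambda(\eta u)\le Ce^{-32r}\En_\lambda(e^\psi u).\qedhere
\]
\end{proof}

\begin{lemma}\label{variance}
If $x\notin A$ and $U(x)=0$, then $G_A^U(x,x)\ge c$. Let $t=\dist(x,A)$. If $d>2s$ then $G_A(x,x)\le g$, and if $d=2s$ then $G_A(x,x)\le C\log(2+t)$. For large $t$,
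\[
G_A(x,x)\ge g-t^{-1/2}\quad(d>2s),\qquad G_A(x,x)\ge\sigma_d\log t-C\log\log t\quad(d=2s).
\]
\end{lemma}

\begin{proof}
For the first bound take $u=\delta_x$ in \eqref{var}. The upper bound for $d>2s$ holds because $G_\emptyset(x,x)=g$. For $d=2s$ use $|u(x)-u(y)|^2\le C\En(u)\int|1-e^{ik\cdot(x-y)}|^2\omega^{-1}\dd k$ with $y\in A$ nearest to $x$.

For the lower bounds let $T=t/\log^2t$ and $U=T^{-2s}$. Lemma~\ref{weights}(b) gives $G_A(x,x)\ge(1-Ce^{-c\log^2t})G_\emptyset^U(x,x)$. The Fourier integral for $G_\emptyset^U(x,x)$ equals $g-O(1/T)$ if $d>2s$, and $\sigma_d\log T+O(1)$ if $d=2s$.
\end{proof}

The next lemma is a local variant of the multipolar Hardy--Rellich inequality in \cite{Sch}.

\begin{lemma}\label{poincare}
Let $Q$ be a dyadic cube of side $T\ge\ell_*$ which is dense for $A$, and let $u|_A=0$. Then $\|\nabla^ju\|_Q\le CT^{s-j}\|\nabla^su\|_{Q^*}$ for $j<s$. Consequently $\mathrm P(\mathsf X,T)$ holds for every union $\mathsf X$ of dense cubes of side $T$.
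\end{lemma}

\begin{proof}
Let $2Q$ be the concentric cube of side $2T$. By the usual Poincar\'e inequality there is a polynomial $P$ of degree less than $s$ such that $w=u-P$ satisfies $\|\nabla^jw\|_{2Q}\le CT^{s-j}\|\nabla^su\|_{Q^*}$ for $j<s$.

For a cell $q\subset Q$, choose $P_q$ for $w$ in the same way. Multiply $w-P_q$ by a cut-off which equals $1$ on $q$ and is supported well inside $2q$. Then \eqref{var} and Lemma~\ref{variance} give $|w-P_q|^2\le Cg\|\nabla^su\|^2_{q^*}$ on $q$. Also $\max_qP_q^2\le C\ell_1^{-d}\|P_q\|_q^2$. Since $d\ge2s$, it follows that
\[
\max_qw^2\le Cg\|\nabla^su\|_{q^*}^2+C\ell_1^{-d}\|w\|_q^2 .
\]
Pick a point $x_q\in A$ in each occupied cell, so that $P(x_q)=-w(x_q)$. As $g\ell_1^d\le C\ell^{2s}$, summing gives
\[
\ell_1^d\sum_qP(x_q)^2\le CT^{2s}\|\nabla^su\|^2_{Q^*}.
\]
The polynomial $P$ is affine and $\ell_1/T\to0$. So $|P|\ge c\max_Q|P|$ throughout at least three quarters of the cells, and the left side is at least $c\|P\|_Q^2$. Finally $T\|\nabla P\|_Q\le C\|P\|_Q$, and the lemma follows.
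\end{proof}

\begin{lemma}\label{onepin}
Fix $M$. Suppose $A^c$ is finite and $(A,0)$ satisfies $\mathrm P(\Z^d,M\ell_*)$. For $y\notin A$ let $h=G_A(\cdot,y)/\sqrt{G_A(y,y)}$, so that $G_A-G_{A\cup\{y\}}=h\otimes h$. Then there is $c=c(M)>0$ such that $e^{cd_y(x)}h(x)^2\le CG_A(x,x)$ for all $x$, and
\[
\mu\sum_xe^{cd_y(x)}h(x)^2\to0\qquad\text{as }\eps\to0,\text{ uniformly in }A\text{ and }y.
\]
\end{lemma}

\begin{proof}
For every function $\eta$ we have $\En(h,\eta h)=\eta(y)$. Lemma~\ref{weights}(a) therefore gives $\En(e^\psi h)\le C$, where $\psi$ is a mollification of $cd_y$. With \eqref{var} this proves the pointwise bound. With $\mathrm P$ it proves $\mu\|e^{cd_y}h\|^2\le C$. By the Cauchy--Schwarz inequality it remains to show that $\mu\|h\|^2\to0$.

Let $T_j=2^{-j}\ell$ and
\[
a_j=\sum_{i<s}T_j^{-2(s-i)}\|\nabla^ih\|^2_{\{|x-y|\le2T_j\}}.
\]
Let $e_n^2$ be the integral of $(\omega+\mu)|\hat h|^2$ over the shell $1/T_{n-1}<|k|\le1/T_n$, or over $|k|\le1/\ell$ if $n=0$. Then $\sum_ne_n^2\le C$. The frequencies $|k|>1/T_j$ contribute at most $C$ to $\sqrt{a_j}$. The $n$th shell contributes at most $CT_n^{s-i-d/2}e_n$ to $\|\nabla^ih\|_\infty$. Since $d\ge2s$, we get $\sqrt{a_j}\le C+C\sum_{n\le j}e_n$. Hardy's inequality for sequences now gives $\sum_{1\le j\le\log_2\ell}a_j/j^2\le C$.

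Fix a large integer $J_0$ and let $\eps$ be small. One of the numbers $J=2^iJ_0$, $0\le i<J_0$, satisfies
\[
b^2:=J^{-2}\sum_{J\le j<2J}a_j\le C/J_0 .
\]
Let $\eta$ be the average over $J\le j<2J$ of smooth cut-offs which vanish for $|x-y|\le T_j/2$ and equal $1$ for $|x-y|\ge T_j$. By the Leibniz rule, $\nabla^s(\eta h)-\eta\nabla^sh$ and $\nabla^s(\eta^2h)-\eta^2\nabla^sh$ have norm at most $Cb$. Hence $\En(\eta h)\le\En(h,\eta^2h)+Cb=Cb$. It follows that
\[
\mu\|h\|^2\le\mu\|\eta h\|^2+\mu\|h\|^2_{\{|x-y|\le T_J\}}\le Cb+4^{-J}a_J\le CJ_0^{-1/2}.
\]
Since $J_0$ is arbitrary, the proof is complete.
\end{proof}

\section{Homogenisation}\label{AppB}

The mass term $\mu$ is the lattice analogue of the ``strange term'' of Cioranescu and Murat \cite{CM}, on which the heuristic in \cite{Sch} is based. We need a quantitative version in operator norm. The proof treats the sites as point scatterers, in the spirit of \cite{FOT}.

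\begin{proposition}\label{homog}
If the constant $a$ is small and every block is regular for $A$, then $\|S_A-\bar S\|\le C\bar n^{-1/3}$.
\end{proposition}

\begin{proof}
Write $n=\bar n$ and $T=n\ell_2$. For small $a$ we have $\ell_\circ\le T\le\ell/n$. Let $\varphi\ge0$ be smooth, equal to $1$ on $|k|\le1$ and to $0$ on $|k|\ge2$. Let $R=(L+\lambda)^{-1}$, let $K$ have the symbol $(\omega(k)+\lambda+T^{-2s}\varphi(Tk))^{-1}$, and let $H=(R-K)^{1/2}$. The symbol of $H$ is supported in $|k|\le2/T$, and as operators
\[
c\le K\le CT^{2s}\le C/(\lambda n^2),\qquad H^2\le1/\lambda .
\]

\step{High frequencies}
We have $|\partial^\alpha\widehat K|\le C_\alpha(|k|+1/T)^{-2s-|\alpha|}$. A dyadic partition of unity and integration by parts give
\[
|K(x)|\le C\sum_{j\ge0\colon2^j\le T}2^{j(2s-d)}(1+2^{-j}|x|)^{-d-1}.
\]
For $|x|\ge\ell_\circ$ this is at most $Cb(1+|x|/T)^{-d-1}$, where $b=1/\ell_\circ$ if $d>2s$ and $b=\log g$ if $d=2s$. So, for small $a$,
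\begin{equation}\label{schur}
\sup_x\sum_{y\in A,\ |y-x|>\ell_\circ}|K(x-y)|\le Cbn^{d+1}\le\sqrt g/n,\qquad K(0)=g(1+O(1/n)).
\end{equation}
The second relation holds because $K(0)=g-O(1/T)$ if $d>2s$, and $K(0)=\sigma_d\log T+O(1)$ if $d=2s$.

Let $J$ be the restriction to $A$. Let $A''$ be the set of crowded points and $A'=A\setminus A''$. Let $D$ be the operator on $\ell^2(A')\oplus\ell^2(A'')$ which is $g$ times the identity on the first summand and the restriction of $K$ on the second. Then $D\ge c$, and $JKJ^*-D$ vanishes on $A''\times A''$. Schur's test and \eqref{schur} give
\[
D^{-1/2}JKJ^*D^{-1/2}=1+O(1/n).
\]
In particular $Y=D^{-1/2}JK$ satisfies $\|Y\|^2\le C\|K\|\le C/(\lambda n^2)$.

\step{Low frequencies}
Let $X=D^{-1/2}JH$ and $u=Hf$. Then
\[
\|Xf\|^2=g^{-1}\sum_{x\in A'}u(x)^2+O\Big(\sum_{x\in A''}u(x)^2\Big).
\]
The function $u$ is reproduced by convolution with a rapidly decaying smooth kernel of width $T$. Hence, summing over all blocks $q$,
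\[
\ell_2^d\sum_q\max_qu^2\le C\|u\|^2,\qquad\ell_2^d\sum_q\big(\max_qu-\min_qu\big)^2\le Cn^{-2}\|u\|^2 .
\]
Since $n/g=\mu\ell_2^d$, regularity gives $\|Xf\|^2=\mu\|u\|^2(1+O(n^{-1/3}))$. In other words, $X^*X=\mu H^2+O(n^{-1/3})$, and in particular $\|X\|\le C$.

\step{Conclusion}
Conditioning on the values on $A$ gives $G_A^\lambda=R-RJ^*(JRJ^*)^{-1}JR$. In our notation this reads
\[
G_A^\lambda=H^2+K-(XH+Y)^*\big(1+XX^*+O(1/n)\big)^{-1}(XH+Y).
\]
Using $1-X^*(1+XX^*)^{-1}X=(1+X^*X)^{-1}$, we obtain
\[
S_A=\lambda H(1+X^*X)^{-1}H+O(1/n)=\lambda R(1+\mu R)^{-1}+O(n^{-1/3})=\bar S+O(n^{-1/3}).\qedhere
\]
\end{proof}

\begin{thebibliography}{BCK17}

\bibitem[AKW]{AKW} S.~Adams, A.~Kister and H.~Weber, Sample path large deviations for Laplacian models in $(1+1)$-dimensions, \emph{Electron. J. Probab.} \textbf{21} (2016); arXiv:1602.02226.

\bibitem[Ag]{Ag} S.~Agmon, \emph{Lectures on exponential decay of solutions of second-order elliptic equations}, Princeton University Press, 1982.

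\bibitem[BCK16]{BCK16} E.~Bolthausen, A.~Cipriani and N.~Kurt, Fast decay of covariances under $\delta$-pinning in the critical and supercritical membrane model, arXiv:1601.01513.

\bibitem[BCK17]{BCK17} E.~Bolthausen, A.~Cipriani and N.~Kurt, Exponential decay of covariances for the supercritical membrane model, \emph{Comm. Math. Phys.} \textbf{353} (2017); arXiv:1609.04258.

\bibitem[BV]{BV} E.~Bolthausen and Y.~Velenik, Critical behavior of the massless free field at the depinning transition, \emph{Comm. Math. Phys.} \textbf{223} (2001); arXiv:math/0010291.

\bibitem[Bo]{Bo} J.~Bourgain, On a homogenization problem, \emph{J. Stat. Phys.} \textbf{172} (2018).

\bibitem[CIV]{CIV} M.~Campanino, D.~Ioffe and Y.~Velenik, Ornstein--Zernike theory for finite range Ising models above $T_c$, \emph{Probab. Theory Related Fields} \textbf{125} (2003).

\bibitem[CM]{CM} D.~Cioranescu and F.~Murat, A strange term coming from nowhere, in \emph{Topics in the mathematical modelling of composite materials}, Birkh\"auser, 1997.

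\bibitem[DV]{DV} J.-D.~Deuschel and Y.~Velenik, Non-Gaussian surface pinned by a weak potential, \emph{Probab. Theory Related Fields} \textbf{116} (2000).

\bibitem[Do]{Do} R.~L.~Dobrushin, The description of a random field by means of conditional probabilities and conditions of its regularity, \emph{Theory Probab. Appl.} \textbf{13} (1968).

\bibitem[FOT]{FOT} R.~Figari, E.~Orlandi and S.~Teta, The Laplacian in regions with many small obstacles: fluctuations around the limit operator, \emph{J. Stat. Phys.} \textbf{41} (1985).

\bibitem[GHM]{GHM} H.-O.~Georgii, O.~H\"aggstr\"om and C.~Maes, The random geometry of equilibrium phases, in \emph{Phase transitions and critical phenomena}, Vol.~18, Academic Press, 2001.

\bibitem[IV]{IV} D.~Ioffe and Y.~Velenik, A note on the decay of correlations under $\delta$-pinning, \emph{Probab. Theory Related Fields} \textbf{116} (2000).

\bibitem[KMZ]{KMZ} E.~Kosygina, T.~S.~Mountford and M.~P.~W.~Zerner, Lyapunov exponents of Green's functions for random potentials tending to zero, \emph{Probab. Theory Related Fields} \textbf{150} (2011); arXiv:0903.4928.

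\bibitem[MM]{MM} T.~Mountford and J.-C.~Mourrat, Lyapunov exponents of random walks in small random potential: the lower bound, \emph{Comm. Math. Phys.} \textbf{323} (2013); arXiv:1206.6568.

\bibitem[Sch]{Sch} F.~Schweiger, Pinning for the critical and supercritical membrane model, \emph{Probab. Math. Phys.} \textbf{2} (2021), 745--820; arXiv:2005.14701.

\bibitem[Si]{Si} B.~Simon, Correlation inequalities and the decay of correlations in ferromagnets, \emph{Comm. Math. Phys.} \textbf{77} (1980).

\bibitem[SW]{SW} R.~Speicher and R.~Woroudi, Boolean convolution, in \emph{Free probability theory}, Fields Inst. Commun. \textbf{12}, Amer. Math. Soc., 1997.

\end{thebibliography}

\end{document}
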